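\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\def\PP{{\mathbf P}}
\def\OO{{\mathcal O}}
\def\MM{{\mathcal M}}
\def\NN{{\mathcal N}}
\def\ZZ{{\mathbf Z}}
\def\Hom{\operatorname{Hom}}
\def\RHom{\mathbf R\mathcal Hom}
\def\Pic{\operatorname{Pic}}
\def\Coh{\operatorname{Coh}}
\def\ch{\operatorname{ch}}
\newcommand{\tw}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition/notation}[theorem]{Definition/Notation}

\begin{document}

\title[Higher Castelnuovo theory and Prym varieties]{Higher Castelnuovo theory and the Schottky problem for Prym varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
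\maketitle

\setlength{\parskip}{.1 in}

\section{Introduction}

The purpose of this article is to carry Castelnuovo theory on principally polarized abelian varieties (ppav's) beyond its extremal case. Pareschi and Popa \cite{pp} proved that if $g+2$ points in theta-general position on an irreducible ppav of dimension $g$ impose dependent conditions on all translates of $|2\Theta|$, then they lie on an Abel-Jacobi curve. They suggested that larger sets of this kind should be accounted for by curves of low degree, and they conjectured a corresponding characterization of Prym varieties. We prove both statements for Hodge general ppav's of large dimension. The first one holds up to a number of conditions which is almost quadratic in $g$.

Let $(A,\Theta)$ be a complex ppav and let $\theta=[\Theta]$. We call it \emph{Hodge general} if all its Hodge classes are polynomials in $\theta$. Very general Jacobians and very general Prym varieties have this property. A curve \emph{has class $m$} if its cohomology class is $m\,\theta^{g-1}/(g-1)!$, in which case its degree is $mg$. For a finite set $\Gamma\subset A$, let $n(\Gamma)$ be the number of conditions imposed by $\Gamma$ on $|\OO_A(2\Theta)\otimes\alpha|$ for general $\alpha\in\widehat A$. We say that $\Gamma$ is \emph{dependent} if $n(\Gamma)<|\Gamma|$. A non-empty $\Gamma$ is a \emph{Cayley-Bacharach set} if $n(\Gamma-\{p\})=n(\Gamma)$ for all $p\in\Gamma$. Every minimal dependent set is a Cayley-Bacharach set.

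\begin{theoremalpha}[``Higher Castelnuovo-Schottky Lemma'']\label{A}
Let $(A,\Theta)$ be a Hodge general ppav of dimension $g\ge 6000$, and let $\Gamma\subset A$ be a Cayley-Bacharach set with
$$n(\Gamma)\le \Bigl(\frac{g}{6\log g}\Bigr)^2 .$$
Then $\Gamma$ lies on a curve of class $m$, where $m\le g/(9\log g)$ and
$$mg-36m^2\le n(\Gamma).$$
In particular the curve has degree at most $n(\Gamma)/(1-4/\log g)$.
\end{theoremalpha}

There is no general position hypothesis, and $\Gamma$ may have as few as $n(\Gamma)+1$ points. One consequence is that, in this range, the size of the smallest dependent set determines the smallest Prym-Tyurin exponent of $A$ up to a factor of about two (Corollary \ref{strat}).

The proof runs as follows. As $\alpha$ varies, the restrictions to $\Gamma$ of the sections of $\OO_A(2\Theta)\otimes\alpha$ form a sheaf $F$ of rank $n(\Gamma)$ on $\widehat A$. Products of two theta functions give sections of all the twists of $F(\Theta)$. We pull $F$ back by a large isogeny and cut it down by divisors which are very small compared to the pulled back polarization. The main technical result says that tilt stability survives restriction to the surfaces obtained in this way (Theorem \ref{restriction}). A count of sections then shows that all products of theta functions come from one step $G$ of a Harder-Narasimhan filtration of $F$. The higher Chern characters of $G$ are integers of absolute value less than one. They therefore vanish, and this makes $G$ the Fourier-Mukai transform of a sheaf on a curve (Proposition \ref{picard}). That curve passes through $\Gamma$.

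When $m=2$ the estimates can be made exact. By a \emph{Prym variety} we mean a ppav in the closure of the locus of Pryms of \'etale double covers, so Jacobians are included. The \emph{divisor class} of a set of points, introduced in \cite[\S7]{pp}, is recalled in \S4.

\begin{theoremalpha}\label{B}
Let $(A,\Theta)$ be a Hodge general ppav of dimension $g\ge 6000$.
\begin{enumerate}
\item $(A,\Theta)$ is a Prym variety if and only if it contains a dependent set of $2g+1$ points.
\item A Cayley-Bacharach set $\Gamma\subset A$ with divisor class $2\theta$ has $n(\Gamma)\ge 2g$. If equality holds, then $(A,\Theta)$ is a Prym variety and $\Gamma$ lies on a curve of class $2$ and arithmetic genus $2g+1$.
\end{enumerate}
\end{theoremalpha}

Equality in (2) is attained by general points on an Abel-Prym curve \cite[Example 7.2]{pp}. Part (2) is thus the Prym conjecture stated at the end of \cite[\S2]{pp}, for these ppav's. The conjecture was made for all ppav's, and our method does not reach those with additional Hodge classes or of small dimension. The next section places the results among earlier work.

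\section{Higher Castelnuovo theory in projective space and on ppav's}

We add a few entries to the comparison drawn in \cite[\S2]{pp}.

\noindent\textbf{(1).[The extremal case]} (a) In $\PP^r$, $2r+3$ points in linearly general position imposing $2r+1$ conditions on quadrics lie on a rational normal curve.\\
(b) The analogue for ppav's is due to Pareschi and Popa \cite{pp} and, under a different general position hypothesis, to Grushevsky \cite{g1}. Gulbrandsen and Lahoz \cite{gl} extended it to finite schemes.

\noindent\textbf{(2).[More conditions]} (a) Following work of Fano, Eisenbud and Harris \cite{eh} predicted that, for $m$ not too large, $2r+2m+1$ points in uniform position imposing $2r+m$ conditions on quadrics lie on a curve of degree at most $r+m-1$. Here the number of points exceeds the number of conditions by $m+1$.\\
(b) In Theorem \ref{A} an excess of one point is always enough.

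\noindent\textbf{(3).[Curves of low degree]} (a) In $\PP^r$ there are non-degenerate curves of all degrees $\ge r$.\\
(b) A curve of class $m$ makes $A$ a Prym-Tyurin variety of exponent $m$ \cite[\S12.2]{bl}. The case $m=1$ gives Jacobians, by Matsusaka's criterion \cite[\S11.8]{bl}, and the case $m=2$ was classified by Welters \cite{w2}. On a very general ppav, Engel and Schreieder \cite{es} have shown that $m$ is divisible by all primes $\le g/2$. Prym varieties were characterized by Grushevsky and Krichever \cite{gk} through a symmetric pair of quadrisecant planes to the Kummer variety. A characterization by dependent sets is asked for in \cite{pp} and in the survey \cite{g2}.

\noindent\textbf{(4).[Stability]} (a) On a surface, Reider's method produces a curve through a small Cayley-Bacharach set by destabilizing a vector bundle. Arcara and Bertram \cite{ab} recast this in terms of tilt stability.\\
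(b) On abelian surfaces, Lahoz and Rojas \cite{lr} showed that tilt stability computes the cohomological rank functions of \cite{jp}. We use this idea on small surfaces inside a ppav of large dimension. Rescaling by multiplication maps is borrowed from \cite{jp} and from Bayer, Macr\`i and Stellari \cite{bms}. The restriction theorem is modelled on that of Grauert and M\"ulich, and the count of sections on that of Le Potier and Simpson \cite[Ch.~3]{hl}.

\section{Stability and cohomology on small complete intersections}

From now on $(A,\Theta)$ is Hodge general, $g\ge3$, and $\Theta$ is symmetric. We write $X=\widehat A$, and denote its principal polarization also by $\Theta$.

\subsection{Numerical invariants and the Fourier-Mukai transform}
Chern characters on an abelian variety are integral, and $\theta^j/j!$ is primitive. So for every object $E$ of the bounded derived category of $X$ we have
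$$\ch(E)=\sum a_j(E)\,\theta^j/j!\qquad\text{with } a_j(E)\in\ZZ .$$
We write $(r,c,a)=(a_0,a_1,a_2)$, and call $c$ the degree and $\mu=c/r$ the slope. The \emph{slopes} of a torsion-free sheaf are those of its Harder-Narasimhan (HN) factors. A semistable sheaf satisfies Bogomolov's inequality $ra\le c^2$. Hence
\begin{equation}\label{bog}
a(E)\le s\cdot c(E)\quad\text{if $E$ is torsion-free with slopes in $[0,s]$.}
\end{equation}

Let $\Phi:D^b(A)\to D^b(X)$ be Mukai's equivalence \cite{m}, so that $\Phi(\mathcal F)$ has derived fiber $\mathbf R\Gamma(\mathcal F\otimes\alpha)$ at $\alpha$. We write $\Phi^i$ for its cohomology sheaves. The skyscraper sheaf at $p\in A$ goes to a line bundle $P_p\in\Pic^0(X)$. For $k\ge1$ there is a semistable bundle $W_k$ of slope $1/k$ with
$$\Phi(\OO(k\Theta))=W_k^\vee,\qquad \Phi(\OO(-k\Theta))=W_k[-g],\qquad k_X^*W_k\cong\OO(k\Theta)^{\oplus k^g}.$$
In particular $W_1=\OO(\Theta)$. Twisting by $\alpha$ on $A$ becomes translation on $X$, and the translates of $W_k$ are its twists by $\Pic^0(X)$.

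\subsection{Small complete intersections}
Let $b$ be a large multiple of $3$, let $\pi:X\to X$ be multiplication by $b$, and let $H=\OO(b\Theta)$. The class of $H$ is $\frac1b\pi^*\theta$. Let
$$S_1\subset S_2\subset\dots\subset S_g=X,\qquad \dim S_j=j,$$
be the geometric generic flag of complete intersections of divisors in $|H|$. Slopes on $S_j$ are normalized so that $\pi^*\theta$ has slope $1$.

\begin{definition/notation}
For $E\in D^b(X)$ and $t\in\frac1b\ZZ$ put $E\tw t=\pi^*E\otimes H^{bt}$ and
$$u^i_j(E,t)=\frac{j!\;h^i(S_j,E\tw t)}{(\pi^*\theta)^j\cdot S_j}.$$
The symbol $o(1)$ refers to $b\to\infty$ with $E$ fixed, uniformly for bounded $t$.
\end{definition/notation}

The restriction sequences give
\begin{align}
u^i_j(E,t)&\le u^i_j(E,t-\tfrac1b)+\tfrac jb\,u^i_{j-1}(E,t),\label{up}\\
u^i_j(E,t-\tfrac1b)&\le u^i_j(E,t)+\tfrac jb\,u^{i-1}_{j-1}(E,t).\label{down}
\end{align}
The normal bundle of $S_j$ is a sum of copies of $H$, so Riemann-Roch gives
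\begin{equation}\label{rr}
\textstyle\sum_i(-1)^iu^i_j(E,0)=a_j(E)+o(1).
\end{equation}
Since $\pi_*\OO$ is a sum of $b^{2g}$ elements of $\Pic^0(X)$, semicontinuity gives, for $k$ dividing $b$ and $P\in\Pic^0(X)$ general,
\begin{equation}\label{generic}
h^i(X,E\otimes W_k\otimes P)\le k^g\,u^i_g(E,1/k).
\end{equation}

Let $E$ be torsion-free of rank $r$. By the Grauert-M\"ulich theorem \cite[Theorem 3.1.2]{hl}, consecutive slopes of the restriction of a semistable sheaf to $S_j$ differ by at most $1/b$. Hence the slopes of $\pi^*E|_{S_j}$ lie in $[\mu_{\min}(E)-o(1),\mu_{\max}(E)+o(1)]$. On the curve $S_1$, whose canonical bundle has slope $o(1)$, this yields
\begin{equation}\label{curve}
u^0_1(E,t)\le r(t+\mu_{\max})_++o(1),\qquad u^1_1(E,t)\le r(-t-\mu_{\min})_++o(1).
\end{equation}
For $\epsilon>0$ and $b\gg0$, each of these two numbers is exactly zero when the corresponding bracket is $\le-\epsilon$. Summing (\ref{up}) over $t$ we obtain
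\begin{equation}\label{ls}
u^0_j(E,t)\le r(t+\mu_{\max}(E))_+^j+o(1).
\end{equation}
If $E$ is reflexive and $j\ge2$, then $H^1(S_j,E\tw t)=0$ for fixed $b$ and $t\ll0$. So (\ref{up}) can also be summed from $-\infty$ for $i=1$.

\subsection{Tilt stability}
We work either on $X$ or on the surface $S=S_2$. On $S$ we define $(r,c,a)$ as the degrees of $(\ch_0,\ch_1,2\ch_2)$, normalized so that $E$ and $\pi^*E|_S$ have the same invariants.

Fix real numbers $x<\beta<y$ with $\beta$ rational. Let $\Coh^\beta$ be the abelian category of complexes $B$ with cohomology in degrees $-1$ and $0$, such that $\mathcal H^{-1}(B)$ is torsion-free with slopes $\le\beta$, and $\mathcal H^0(B)$ modulo torsion has slopes $>\beta$. Put
$$\Lambda=a-(x+y)c+xy\,r,\qquad \nu=\frac{\Lambda}{2(c-\beta r)},$$
with $\nu=+\infty$ when the denominator vanishes. Up to an additive constant, $\nu$ is the usual tilt slope at the point $(\beta,\omega)$ of the upper half plane, where $\omega^2=(\beta-x)(y-\beta)$. Objects of $\Coh^\beta$ have unique HN filtrations with respect to $\nu$. An object with $c-\beta r=0$ has $\Lambda\ge0$, and on $S$ the inequality is strict unless the object is zero. See \cite[Appendix B]{bms} and \cite[\S2]{blms}.

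Let $x_-(\nu)<x_+(\nu)$ be the endpoints of the semicircle through $(\beta,\omega)$ with center $\frac{x+y}2+\nu$ on the real axis. Both functions have positive derivative, and $x_-(0)=x$, $x_+(0)=y$. We write $x_\pm(B)$ for $x_\pm(\nu(B))$. On $S$ we use two standard facts (\cite[\S6]{ms}; cf.\ \cite[Lemma 4.3]{bms}). A semistable object of finite slope stays semistable along its own semicircle. A line bundle $M$ of class $z\,\pi^*\theta$ is stable for $\beta<z$, and $M[1]$ is stable for $\beta>z$; its semicircle has $z$ as an endpoint. For semistable $B,B'$ of finite slope it follows that
\begin{align}
&\Hom(M,B)=0\ \text{ if } z>x_+(B),\qquad \Hom(B,M[1])=0\ \text{ if } z<x_-(B),\label{linehom}\\
&\Hom(B\otimes M^{-1},B')=0\ \text{ if } 0\le z<x_\pm(B)-x_\pm(B')\text{ for both signs.}\label{twisthom}
\end{align}
For (\ref{twisthom}), compare the slopes of $B\otimes M^{-1}$ and $B'$ at the point where their semicircles cross.

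\begin{definition/notation}
Let $E$ be a reflexive sheaf with slopes $>\beta$. We denote by $G=G_{x,y}(E)$ the step of its $\nu$-HN filtration made of the factors with $\nu>0$. It is a sheaf, since subobjects of sheaves in $\Coh^\beta$ are sheaves. We denote by $Q$ the quotient in $\Coh^\beta$, i.e.\ the complex $[G\to E]$ in degrees $-1,0$, and by $K=\mathcal H^{-1}(Q)$ the kernel of $G\to E$.
\end{definition/notation}

\begin{lemma}\label{step}
The sheaf $G$ is reflexive with slopes $>y$, and $K$ has slopes $\le x$. Among the subobjects of $E$, $G$ maximizes $\Lambda$. On $S$ it is the only maximizer, provided no HN factor of $E$ has $\nu=0$.
\end{lemma}
\begin{proof}
$G$ is torsion-free because $K$ and $E$ are. The map $G^{\vee\vee}\to E\to Q$ factors through $G^{\vee\vee}/G$, which has $\nu=+\infty$, so it is zero. Hence $G^{\vee\vee}\to E$ lifts to a retraction $G^{\vee\vee}\to G$, and $G$ is reflexive.

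A $\mu$-semistable sheaf has $\Lambda\le r(\mu-x)(\mu-y)$. The last $\mu$-HN factor of $G$ is a quotient of $G$ in $\Coh^\beta$, so it has $\Lambda>0$ and thus $\mu>y$. If $K'$ is the first $\mu$-HN factor of $K$, then $K'[1]$ is a subobject of $Q$, so $\Lambda(K')\ge0$ and thus $\mu(K')\le x$. Finally, for a subobject $B\subset E$ we have $\Lambda(B)=\Lambda(G)-\Lambda(G/B\cap G)+\Lambda(B/B\cap G)$. The last assertions follow, since $B/B\cap G\subset Q$.
\end{proof}

\subsection{The restriction theorem}

\begin{theorem}\label{restriction}
Let $E$ be a reflexive sheaf on $X$ with slopes $>\beta$, and let $G=G_{x,y}(E)$ and $Q$ be as above. For every $\epsilon>0$ and all $b\gg0$,
$$H^0(S,Q\tw t)=0\ \text{ for } t\le -y-\epsilon,\qquad H^1(S,G\tw t)=0\ \text{ for } t\ge -x+\epsilon .$$
\end{theorem}
\begin{proof}
Choose $\eta>0$ such that $x_+(\eta)<y+\epsilon$ and no HN factor of $E$ has $\nu\in(0,\eta]$. Put $E_S=\pi^*E|_S$. We will show that for some $\nu'\in(0,\eta)$ the sheaf $\pi^*G|_S$ is the step of the HN filtration of $E_S$ made of the factors with $\nu>\nu'$. The theorem then follows from (\ref{linehom}) and Serre duality, as $\omega_S$ has slope $(g-2)/b$.

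Let $\Pi=|H|^{g-2}$, let $\Bbbk$ be its function field, and let $\mathcal S\subset X\times\Pi$ be the universal intersection. The projection $\rho:\mathcal S\to X$ is a fiber product of projective bundles. The generic fiber $S_\Bbbk$ of $\mathcal S\to\Pi$ is a model of $S$ over $\Bbbk$.

\noindent\emph{Step 1: a gap in the filtration.} By uniqueness and Galois descent, the steps $E_i\to E_S$ of the HN filtration are defined over $\Bbbk$. The group $\Pic(\mathcal S)$ is generated by $\Pic(X)$ and $\Pic(\Pi)$, so $\det E_i$ is the restriction of a line bundle $M_i$ on $X$. The group $X[b]$ preserves $|H|$ and $\pi^*E$. It therefore acts on $S_\Bbbk$ and preserves each $E_i$. Since $\Pic^0(X)\to\Pic(S)$ is injective, $M_i$ is invariant under $X[b]$, so its class is a multiple of $b\theta$. In other words $c(E_i)\in\frac1b\ZZ$.

As $E_S$ is torsion-free, no factor has $\nu=+\infty$. If $q$ is the denominator of $\beta$, every factor thus has $c-\beta r\ge 1/(qb)$, and there are $O(b)$ factors. So $(0,\eta)$ contains an interval of length $\ge C/b$ free of slopes of $E_S$, with $C>0$ independent of $b$. Let $\nu'$ be its midpoint. Let $\phi:G_S\to E_S$ be the step made of the factors with $\nu>\nu'$, with quotient $Q_S$ and kernel $K_S$. Lemma \ref{step}, applied to the pair $x_\pm(\nu')$, shows that $G_S$ is locally free with slopes $>y$.

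\noindent\emph{Step 2: vanishing.} The line bundle $L=\OO(3\Theta)$ has slope $3/b^2$, which is much smaller than the gap. By (\ref{twisthom}), and by comparing $\mu$-slopes, we get for $b\gg0$
$$\Hom(G_S\otimes L^{-1},Q_S)=0,\qquad \Hom(G_S\otimes L^{-i},K_S)=0\quad (i=0,1,2).$$
Let $T$ be the relative tangent bundle of $\rho$, restricted to $S_\Bbbk$. We claim that
\begin{equation}\label{Tvanishing}
\Hom(T\otimes G_S,Q_S)=0,\qquad \Hom(T^{\otimes 2}\otimes G_S,K_S)=0 .
\end{equation}
Let $M_H$ be the kernel of $H^0(H)\otimes\OO\to H$. Then $T$ is a direct summand of $M_H^{\oplus(g-2)}|_{S_\Bbbk}$, a complement being spanned by the equations of $S$. The line bundle $L$ embeds $X$ as a projectively normal variety \cite[\S7.3]{bl}. So $M_H$ is a direct summand of the restriction of the corresponding kernel $M$ for $\OO(b/3)$ on the ambient projective space. Now $M$ is $1$-regular. Hence there is an exact sequence $0\to N\to\OO(-1)^{\oplus l}\to M\to0$ with $N(2)$ globally generated. The second vanishing in (\ref{Tvanishing}) is then immediate. The first follows from the exact sequence
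$$\Hom(N\otimes G_S,K_S)\to\Hom(M\otimes G_S,Q_S)\to\Hom(L^{-1}\otimes G_S,Q_S)^{\oplus l}.$$

\noindent\emph{Step 3: a connection.} Being pulled back from $X$, $E_S$ carries a flat connection along the fibers of $\rho$. Let $\mathcal D_1$ be the sheaf of relative differential operators of order $\le1$, and let $J=\mathcal D_1\otimes G_S$, an extension of $T\otimes G_S$ by $G_S$. The connection extends $\phi$ to an $\OO$-linear map $J\to E_S$. By (\ref{Tvanishing}) we have $\Hom(J,Q_S)=0$, so this map lifts to $J\to G_S$. The lift is the identity on $G_S$ because $\Hom(G_S,K_S)=0$. It is thus a relative connection on $G_S$ for which $\phi$ is horizontal. Its curvature maps $\bigwedge^2T\otimes G_S$ to $K_S$, and so vanishes by (\ref{Tvanishing}).

\noindent\emph{Step 4: descent to $X$.} Spread out $G_S$, $\phi$ and the connection over an open subset of $\Pi$. Let $Y\subset X$ be the surface given by a general closed point $o$ of this subset. Locally on $Y$, the formal completion of $\mathcal S$ along the fiber over $o$ is the product of the completion $X_{/Y}$ and a formal polydisc. Taking horizontal sections, we see that on this completion $(G_S,\phi)$ is pulled back from a vector bundle on $X_{/Y}$ with a map to $\pi^*E$.

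Since $Y$ is a complete intersection of dimension two in $X$, the effective Lefschetz condition holds \cite[Ch.~IV, Theorem 1.5]{h}: vector bundles on $X_{/Y}$, and maps between them, extend to a Zariski neighborhood of $Y$. The complement of such a neighborhood has codimension $\ge3$. We obtain a map of reflexive sheaves $\widetilde G\to\pi^*E$ on $X$. By Grothendieck's existence theorem, its pullback to $\mathcal S$ agrees with $\phi$ over the complete local ring of $o$. So after a field extension it restricts to $\phi$ on $S$.

\noindent\emph{Step 5: comparison with $G$.} Put $\Lambda'=\Lambda-2\nu'(c-\beta r)$, the function attached to the pair $x_\pm(\nu')$. As $\rho$ is flat, subsheaves and quotients on $X$ restrict to subsheaves and quotients on $S$ with the same slope. Hence, measured against $\pi^*\theta$, $\widetilde G$ has slopes $>\beta$ and the kernel of $\widetilde G\to\pi^*E$ has slopes $\le\beta$. Push-forward by the Galois cover $\pi$ preserves these conditions. So $\pi_*\widetilde G$ is a subobject of $\pi_*\pi^*E=\bigoplus E\otimes P$ in $\Coh^\beta(X)$. By Lemma \ref{step} and the choice of $\eta$,
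$$\Lambda'(G_S)=b^{-2g}\Lambda'(\pi_*\widetilde G)\le\Lambda'(G).$$
On the other hand $G$ has slopes $>y$ and $K$ has slopes $\le x$. By Grauert-M\"ulich, $\pi^*G|_S$ is therefore a subobject of $E_S$ in $\Coh^\beta(S)$ for $b\gg0$. Since $G_S$ is the only maximizer of $\Lambda'$, we conclude that $\pi^*G|_S=G_S$.
\end{proof}

\section{The higher Castelnuovo-Schottky Lemma: statement and related results}

\subsection{Sheaves attached to curves and to points}
A \emph{curve sheaf} is a non-zero sheaf $\NN$ on $A$ of pure dimension one. Its \emph{class} $m$ is that of its support, counted with multiplicities, and $\ch\Phi(\NN)=\chi(\NN)-m\theta$. Its dual is the curve sheaf $\NN^D=\mathcal Ext^{g-1}(\NN,\OO_A)$. Duality gives $H^i(\NN\otimes\alpha)^\vee\cong H^{1-i}(\NN^D\otimes\alpha^{-1})$ and
\begin{equation}\label{duality}
\RHom(\Phi(\NN),\OO_X)\cong\Phi((-1)^*\NN^D)[1].
\end{equation}

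\begin{lemma}\label{basic}
Let $\NN$ be a curve sheaf of class $m$. Then $\Phi^1(\NN)$ modulo torsion has positive slopes, $\Phi^0(\NN)$ is reflexive with negative slopes, and $c(\Phi^1\NN)-c(\Phi^0\NN)=m$.
\end{lemma}
\begin{proof}
For $k\gg0$ and $D\in|k\Theta|$ general, $\Phi^1(\NN)$ is a quotient of $\Phi(\NN(D)|_D)$, which is an iterated extension of line bundles $P_p$. So its slopes are $\ge0$. If it had a torsion-free quotient of slope $0$, it would map non-trivially to some $P_p$. This would give a non-zero map from $\NN[1]$ to a skyscraper sheaf, which is absurd. The assertion on $\Phi^0$ follows from (\ref{duality}), and the last one from the Chern character.
\end{proof}

\begin{definition/notation}
For a finite set $\Gamma\subset A$, let $F_\Gamma$ be the saturation of the image of
$$\Phi(\OO_A(2\Theta))\longrightarrow\Phi(\OO_\Gamma(2\Theta))\cong\bigoplus_{p\in\Gamma}P_p.$$
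It is reflexive of rank $n(\Gamma)$. We put $m(\Gamma)=-c(F_\Gamma)$ and call $m(\Gamma)\theta$ the \emph{divisor class} of $\Gamma$.
\end{definition/notation}

This is the mobile divisor class of \cite[\S7]{pp}. Indeed, let $Z\subset\Gamma$ consist of $n(\Gamma)$ points imposing independent conditions for general $\alpha$. The determinant of $F_\Gamma\to\bigoplus_{p\in Z}P_p$ vanishes on a divisor of class $m(\Gamma)\theta$. This is the divisor along which $Z$ becomes dependent, with the part common to all $Z$ removed. The uniform sets of \cite{pp} are Cayley-Bacharach sets, since any $n(\Gamma)<|\Gamma|$ of their points are generically independent.

\subsection{The statement and some consequences}
Theorem \ref{A} is contained in the following more precise result. Note that $mg-36m^2$ increases with $m$ for $m\le g/72$, and that $g/(9\log g)\le g/72$ for $g\ge6000$.

\begin{theorem}\label{main}
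Let $g\ge6000$, and let $\Gamma$ be a Cayley-Bacharach set with $n=n(\Gamma)\le(g/(6\log g))^2$. There exist a curve sheaf $\MM$, of class $m$, and a surjection $\mathrm{ev}:\MM\to\OO_\Gamma(2\Theta)$ with the following properties.
\begin{enumerate}
\item For general $\alpha$, $\mathrm{ev}$ maps $H^0(\MM\otimes\alpha)$ onto the fiber of $F_\Gamma$, and $H^0(\MM(-\Theta)\otimes\alpha)\ne0$.
\item $m(\Gamma)\le m\le g/(9\log g)$ and $mg-36m^2\le n$.
\item If $m=m(\Gamma)$, then $\MM=\OO_C(2\Theta)$ for a Cohen-Macaulay curve $C\supset\Gamma$, and $n=2mg+1-p_a(C)$.
\end{enumerate}
\end{theorem}

Part (2) answers, in our range, the question which closes \cite{pp}, asking for a lower bound on $n(\Gamma)$ in terms of the divisor class.

\begin{corollary}
If $g\ge6000$, a Cayley-Bacharach set with divisor class $m\theta$ imposes at least $\min\{mg-36m^2,\,(g/(6\log g))^2\}$ conditions.
\end{corollary}

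\begin{corollary}\label{strat}
Let $g\ge6000$, let $N$ be the smallest cardinality of a dependent set in $A$, and let $e$ be the smallest class of a curve in $A$. Then $N\le(2e-1)g+2$. If $N\le(g/(6\log g))^2$, then also $e\le g/(9\log g)$ and $N>eg-36e^2$.
\end{corollary}
\begin{proof}
The second assertion is Theorem \ref{main} for a smallest dependent set. For the first, pull back $\OO_A(2\Theta)\otimes\alpha$ to the normalization of an integral curve of class $e$. If it has at least $l\ge1$ independent sections for every $\alpha$, we get a $(g+l-1)$-dimensional family of effective divisors of degree $2eg$. So $l\le(2e-1)g+1$, and any $(2e-1)g+2$ points of the curve are dependent.
\end{proof}

By \cite{es}, it follows that $N>(g/(6\log g))^2$ on a very general ppav of dimension $g\ge6000$.

\section{Proof of the higher Castelnuovo-Schottky Lemma}

\subsection{Producing curves}

\begin{proposition}\label{picard}
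Let $0<s\le1/4$, and let $F$ be a reflexive sheaf of rank $n$ on $X$ with slopes in $(-s,0)$. Assume $8ns^2<1$. Let $G=G_{-2s,-s}(F)$, for any rational $\beta\in(-2s,-s)$. Then $G$ has rank at most $2n$. If $G\neq0$, there is a curve sheaf $\MM$ of class $m\le2ns$ with
$$\Phi(\MM)\cong\RHom(G^\vee,\OO_X),\qquad\text{and in particular }\ \Phi^0(\MM)\cong G.$$
\end{proposition}
\begin{proof}
Put $w=2s$, $r=r(G)$ and $m=-c(G)$. By Lemma \ref{step}, $G$ has slopes $>-s$ and $K$ has slopes $\le-w$. As $G/K\subset F$, the slopes of $G$ are negative. The additive function $c+wr$ is $\le0$ on $K$ and $\ge0$ on quotients of $F$. Therefore $sr\le -m+wr\le c(F)+wn\le 2sn$, which gives
$$r\le2n,\qquad m\le sr\le2ns,\qquad rw^2<1 .$$
Assume $G\ne0$ and let $E=G^\vee$. Its slopes lie in $(0,s)$.

\noindent\emph{Step 1: the surface.} Fix $\epsilon>0$ and consider $G'=G_{-\epsilon,\epsilon}(E)$, with $\beta=0$. Suppose $G'\ne0$. Then $\Lambda(G')=a(G')-\epsilon^2r(G')>0$, so $a(G')\ge1$. But the kernel of $G'\to E$ has negative slopes and the cokernel has degree $\ge0$. Thus $G'$ has slopes in $(0,s)$ and degree $\le m$, and (\ref{bog}) gives $a(G')\le sm\le rs^2<1$. Hence $G'=0$.

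We apply Theorem \ref{restriction} to $E$, and also to $F$ together with Serre duality. For $b\gg0$ and $j=2$ this gives
\begin{equation}\label{cutoff}
u^0_j(E,t)=0\ \text{ for } t\le-2\epsilon,\qquad u^1_j(E,t)=0\ \text{ for } t\le-w-\epsilon .
\end{equation}
By (\ref{up}) the same holds for all $j\ge2$. Now sum (\ref{up}) from these cutoffs, using $u^1_1(E,t)\le r|t|+o(1)$ from (\ref{curve}). Letting $b\to\infty$ and then $\epsilon\to0$, we find for $j\ge2$
\begin{equation}\label{small}
u^0_j(E,0)=o(1),\qquad u^1_j(E,0)\le j(j-1)\!\int_0^w\! r\,t^{j-1}dt+o(1)=r(j-1)w^j+o(1).
\end{equation}
Since $w\le1/2$, we have $r(j-1)w^j\le rw^2<1$.

\noindent\emph{Step 2: integrality.} Resolving $E$ by sums of powers of $\OO(-\Theta)$, and using the Koszul complex of $S_j$, we find $t_1$ independent of $b$ such that $u^i_j(E,t)=0$ for all $i\ge1$ and $t\ge t_1$. We prove by induction on $j$ that
$$u^i_j(E,t)=o(1)\ \text{ for } i\ge1,\ t\ge0,\qquad\text{and}\qquad a_j(E)=0\ \text{ if } j\ge2 .$$
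For $j=1$ this is (\ref{curve}). Let $j\ge2$. For $i\ge2$ the assertion follows by summing (\ref{down}) between $t$ and $t_1$. Then (\ref{rr}) and (\ref{small}) give
$$a_j(E)=-u^1_j(E,0)+o(1),\qquad\text{hence}\qquad -1<a_j(E)\le0 .$$
As $a_j(E)$ is an integer it is zero, and so $u^1_j(E,0)=o(1)$. Summing (\ref{up}) between $0$ and $t$ completes the induction.

\noindent\emph{Step 3: the transform.} Let $\MM\in D^b(A)$ be the object with $\Phi(\MM)=\RHom(E,\OO_X)$. Since $\Phi$ is an equivalence, Serre duality gives
$$H^{-i}(A,\MM(k\Theta)\otimes\alpha)\cong H^i(X,E\otimes W_k\otimes P)^\vee ,$$
where $P$ is general if $\alpha$ is. For general $\alpha$ this vanishes for all $i\ne0$, by Step 2 and (\ref{generic}). Taking $k\gg0$, we see that $\MM$ is a sheaf. By Step 2, $\ch\Phi(\MM)=r-m\theta$, so $\MM$ has one-dimensional support, of class $m$. A skyscraper subsheaf of $\MM$ would give a non-zero map $P_p\to G$, whereas $G$ has negative slopes. So $\MM$ is pure.
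\end{proof}

\subsection{A genus bound}
For $\NN=\OO_C(\Theta)$, with $C$ reduced, the next result says that $p_a(C)\le mg+18m^2$. Compare the conjectures of Debarre \cite{d}, and the Castelnuovo bound of \cite[Theorem B]{pp}, which is about $m^2g/2$ but holds on all irreducible ppav's.

\begin{proposition}\label{genus}
Let $\NN$ be a curve sheaf of class $m$. Assume that $H^0(\NN''\otimes\alpha)\ne0$, for general $\alpha$, for every curve sheaf $\NN''$ which is a quotient of $\NN$. Then $h^1(\NN\otimes\alpha)\le18m^2$ for general $\alpha$.
\end{proposition}
\begin{proof}
Suppose that $R=\Phi^1(\NN)$ has rank $>18m^2$. Let $R''$ be the last HN factor of $R$ modulo torsion, of rank $h$ and degree $c$. By Lemma \ref{basic}, $1\le c\le c(R)\le m$. Then $c/h\le\mu(R)<1/(18m)$, so $h>18c^2$.

We first show that $a(R'')\ge0$. For $k\gg0$ and $D\in|k\Theta|$ general there is an exact sequence
$$\Phi(\NN|_D)\to B\to R\to0,\qquad B=\Phi^1(\NN(-D)),$$
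where $B$ is locally free with $c(B)=m$ and $a(B)=0$. Choose $k_0$ such that $\NN^D(k_0\Theta)$ is globally generated. By (\ref{duality}), for $k\gg0$ the bundle $B^\vee$ is a quotient of a sum of copies of $W_{k-k_0}^\vee$. So $B$ has slopes $\le1/(k-k_0)$. The kernel $B'$ of $B\to R''$ is an extension of $\ker(R\to R'')$ by a quotient of $\Phi(\NN|_D)$, and neither sheaf has a quotient of negative degree. Hence the slopes of $B'$ lie in $[0,1/(k-k_0)]$. By (\ref{bog}), $a(B')\le m/(k-k_0)<1$. Therefore $a(R'')=-a(B')\ge0$.

The sheaf $F=(R'')^\vee$ is reflexive and semistable, of rank $h$ and degree $-c$, and $a(F)\ge a(R'')\ge0$. As $h>18c^2$, we can choose $s$ with $3c/(2h)<s<1/\sqrt{8h}$. For $(x,y)=(-2s,-s)$ we have $\Lambda(F)=a(F)-3sc+2s^2h>0$, so $G=G_{x,y}(F)\ne0$. By Proposition \ref{picard} and (\ref{duality}), $G^\vee\cong\Phi(\NN')[1]$ for a curve sheaf $\NN'$. In particular $H^0(\NN'\otimes\alpha)=0$ for general $\alpha$. The composition $\Phi(\NN)[1]\to R\to R''\to G^\vee$ is non-zero, so it comes from a non-zero map $\NN\to\NN'$. The image of this map contradicts the hypothesis.
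\end{proof}

\subsection{Proof of the Theorem}

\begin{proof} (of Theorem \ref{main}).
Put $F=F_\Gamma$ and $s=2\log g/g$, so that $8ns^2\le8/9$.

\noindent\emph{Step 1: the slopes of $F$.} The line bundles $P_p$ are pairwise non-isomorphic. So a saturated subsheaf of $\bigoplus P_p$ of degree $\ge0$ is a sum of some of them. The Cayley-Bacharach property says that $F\cap P_p=0$ for all $p$. Hence $F$ has negative slopes.

For $v\in\widehat A$ let $\vartheta_v$ generate $H^0(\OO_A(\Theta)\otimes v)$. Multiplication by $\vartheta_v$ induces a map
$$\lambda_v:\Phi(\OO_A(\Theta)\otimes v^{-1})\longrightarrow F .$$
Its source is of the form $\OO(-\Theta)\otimes P^{-1}$, with $P$ general if $v$ is. By Riemann's addition formula the products $\vartheta_v\vartheta_{\alpha-v}$ span $H^0(\OO_A(2\Theta)\otimes\alpha)$. So the $\lambda_v$, for $v$ in any dense open set, generate $F$ generically. In particular a general $\lambda_v$ maps non-trivially to the last HN factor of $F$. By (\ref{generic}) and (\ref{ls}) we get $1\le n(1+\mu_{\min}(F))_+^g$, whence $\mu_{\min}(F)\ge-\log n/g>-s$. Thus Proposition \ref{picard} applies to $F$. Let $G$ and $Q$ be the resulting objects.

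\noindent\emph{Step 2: a general $\lambda_v$ lifts to $G$.} By Theorem \ref{restriction}, for $b\gg0$ we have $u^0_2(Q,t)=0$ if $t\le s-\epsilon$, and $u^1_2(G,t)=0$ if $t\ge2s+\epsilon$. From the latter, (\ref{down}) and (\ref{curve}) give $u^1_2(G,t)\le2n(4s^2-t^2)_++o(1)$ for $t\ge0$. Together with (\ref{ls}) this yields
$$u^0_2(Q,t)\le u^0_2(F,t)+u^1_2(G,t)\le nt^2+2n(4s^2-t^2)_++o(1),$$
which is at most $7nt^2+o(1)$ for $t\ge s$. As $F$ and $G$ are reflexive, $u^0_j(Q,t)=0$ for $j\ge2$ and $t\ll0$. We can therefore sum (\ref{up}) repeatedly, from $j=3$ to $j=g$. By (\ref{generic}), for general $P$,
\begin{align*}
h^0(Q(\Theta)\otimes P)&\le\frac{g(g-1)(g-2)}2\int_s^17nt^2(1-t)^{g-3}dt
=7n\sum_{i=0}^2\binom gi s^i(1-s)^{g-i}\\
&\le7n\,(gs)^2e^{-(g-2)s}=\frac{28\,n\log^2g}{g^2}\,e^{2s}\le\frac79\,e^{2s}<1 .
\end{align*}
So this group vanishes, and a general $\lambda_v$ lifts to $G$. In particular $G\ne0$.

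\noindent\emph{Step 3: admissible sheaves.} Call a curve sheaf $\MM$ with a map $\mathrm{ev}:\MM\to\OO_\Gamma(2\Theta)$ \emph{admissible} if
\begin{itemize}
\item[(a)] for general $\alpha$, $\mathrm{ev}$ maps $H^0(\MM\otimes\alpha)$ into the fiber of $F$;
\item[(b)] for general $v$, the restriction $\vartheta_v|_\Gamma$ lifts to $H^0(\MM(-\Theta)\otimes v)$.
\end{itemize}
Condition (b) makes $\mathrm{ev}$ surjective. Multiplying the lifts by $\vartheta_{\alpha-v}$, we see that every admissible sheaf satisfies assertion (1).

Let $\MM$ be the sheaf given by Proposition \ref{picard}. Dualize the map $G\to F\subset\bigoplus P_p$ and apply $\RHom(-,\OO_X)$. This extends it to $\Phi(\MM)$, and so defines a map $\mathrm{ev}$ satisfying (a). Condition (b) is Step 2. Hence there is an admissible sheaf of class at most $2ns\le g/(9\log g)$. From now on let $\MM$ be an admissible sheaf of smallest class $m$, and let $\MM'=\ker(\mathrm{ev})$.

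\noindent\emph{Step 4: the class of $\MM$.} We check that Proposition \ref{genus} applies to $\MM(-\Theta)$ and to $(\MM')^D$. If $\MM(-\Theta)$ had a quotient curve sheaf $\NN''$ whose general twist has no sections, then the kernel of $\MM\to\NN''(\Theta)$ would be admissible of smaller class.

If $(\MM')^D$ had such a quotient, there would be a curve sheaf $\mathcal K\subset\MM'$ with $H^1(\mathcal K\otimes\alpha)=0$ for general $\alpha$. Then $\MM/\mathcal K$ satisfies (a) and (b). The image under $\mathrm{ev}$ of its zero-dimensional torsion is a sum of skyscraper sheaves at points $p$. By (a) these points have $P_p\subset F$, so by the Cayley-Bacharach property the image is zero. Dividing by the torsion, we again obtain an admissible sheaf of smaller class.

Consequently $\chi(\MM)=mg+\chi(\MM(-\Theta))\ge mg-18m^2$, and $h^0(\MM'\otimes\alpha)\le18m^2$ for general $\alpha$. This gives
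$$n=h^0(\MM\otimes\alpha)-h^0(\MM'\otimes\alpha)\ge mg-36m^2 .$$
Moreover $\Phi^0(\MM)/\Phi^0(\MM')$ is a subsheaf of $F$ of full rank. By Lemma \ref{basic},
\begin{equation}\label{degrees}
-m(\Gamma)\ \ge\ -m+c(\Phi^1\MM)-c(\Phi^0\MM')\ \ge\ -m .
\end{equation}
This proves (2).

\noindent\emph{Step 5: the case $m=m(\Gamma)$.} By (\ref{degrees}) and Lemma \ref{basic}, $H^1(\MM\otimes\alpha)$ and $H^0(\MM'\otimes\alpha)$ vanish for general $\alpha$. So $n=\chi(\MM)$. Multiplying by a general $\vartheta_v$, we find that $H^0(\MM'(-\Theta)\otimes\alpha)=0$ for \emph{all} $\alpha$. Hence $\Phi(\MM'(-\Theta))[1]$ is a vector bundle. The composition
$$\OO_A(\Theta)\to\OO_\Gamma(\Theta)\to\MM'(-\Theta)[1]$$
thus transforms to a map of vector bundles. This map is generically zero by (b), so it is zero. It follows that the restriction $\OO_A(2\Theta)\to\OO_\Gamma(2\Theta)$ lifts to $\MM$. The image of the lift is of the form $\OO_C(2\Theta)$ and is admissible. It has class $m$ by minimality, so we may take it as $\MM$. This proves (3).
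\end{proof}

\section{Prym varieties}

\subsection{Curves of class two}
The following proof starts from Welters' use of the Torelli theorem \cite{w2}. We give the details because we need the arithmetic genus.

\begin{proposition}\label{two}
An integral curve $C\subset A$ of class $2$ has $p_a(C)\le2g+1$. If equality holds, then $A$ is a Prym variety.
\end{proposition}
\begin{proof}
Let $\varphi:N\to C$ be the normalization, $f:J(N)\to A$ the induced map, and $\hat f:A\to J(N)$ its dual. As $C$ has class $2$, we have $f\hat f=2$ and $\hat f^*\Theta_N\equiv2\Theta$. So $\sigma=1-\hat ff$ is an involution of the polarized Jacobian, and $f\sigma=-f$. By Torelli's theorem $\sigma$ or $-\sigma$ is induced by an automorphism of $N$, and both are if $N$ is hyperelliptic.

We make one observation. Suppose that $-\sigma$ is induced by $j$. Then $\varphi j-\varphi$ is constant, and since $\varphi$ is birational,
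\begin{equation}\label{free}
j=\mathrm{id}\qquad\text{or}\qquad\varphi(jp)\ne\varphi(p)\ \text{ for all } p\in N .
\end{equation}
So $N\to N/j$ is unramified. The $1$-forms coming from $A$ are those coming from $N/j$, hence $\varphi$ is an immersion.

Assume first that $\sigma$ is not induced by an automorphism. Then $N$ is not hyperelliptic and $j$ exists. If $\varphi(p)=\varphi(q)$, applying $\hat f$ gives $p+jp\sim q+jq$, so $q=p$ by (\ref{free}). Thus $C$ is smooth, of genus $g$ or $2g-1$.

Assume now that $\sigma$ is induced by an involution $\iota$, with $2\delta$ fixed points. Then $N$ has genus $2g+1-\delta$, and after a translation $\varphi\iota=-\varphi$. The forms coming from $A$ are the $\iota$-anti-invariant ones. If $N$ is hyperelliptic, $j$ is the product of $\iota$ and the hyperelliptic involution. We check four facts.

(i) \emph{$\varphi$ is an immersion.} We may assume that $N$ is not hyperelliptic. A common zero $p$ of the anti-invariant forms has the same canonical image as $\iota p$, so it is fixed. But invariant forms vanish at fixed points, so all forms would vanish at $p$.

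(ii) \emph{If $\varphi(p)=\varphi(q)$ and $p\ne q$, then $p$ and $q$ are fixed.} We have $p+\iota q\sim q+\iota p$. If these divisors are equal we are done. Otherwise $N$ is hyperelliptic and $q=jp$, against (\ref{free}).

(iii) \emph{The branches at such $p$ and $q$ have distinct tangents.} At a fixed point the tangent direction is the canonical image. If the two images agree, then again $N$ is hyperelliptic and $q=jp$.

(iv) \emph{No three points $p_1,p_2,p_3$ have the same image.} Otherwise write $\OO_N(p_1-p_2)\cong\varphi^*\alpha\otimes M$, with $\alpha\in\widehat A$ and $M$ pulled back from $N/\iota$. Applying $f$ shows that $\alpha$ is $2$-torsion, hence symmetric. So the right-hand side has an $\iota$-linearization whose sign at a fixed point $p$ depends only on $\varphi(p)$. But every linearization of the left-hand side has opposite signs at $p_2$ and $p_3$.

Therefore $C$ is nodal with at most $\delta$ nodes, and $p_a(C)\le2g+1$. If equality holds, then $-1$ acts on $C$ with the nodes as its only fixed points, and does not exchange branches. By Beauville \cite[\S\S3, 6]{b}, the identity component $P$ of the anti-invariant part of $\Pic^0(C)$ is then a Prym variety in our sense, and $\Theta_N$ pulls back to twice its principal polarization. The restriction map $\widehat A\to P$ is an isogeny which respects the principal polarizations, since $\hat f^*\Theta_N\equiv2\Theta$. So it is an isomorphism.
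\end{proof}

\begin{lemma}\label{special}
Let $\NN$ be a torsion-free sheaf of rank one on an integral curve $C\subset A$ of class $2$. If $H^0(\NN\otimes\alpha)$ and $H^1(\NN\otimes\alpha)$ are both non-zero for general $\alpha$, then $\chi(\NN)=0$ and $p_a(C)=2g+1$.
\end{lemma}
\begin{proof}
The sheaves $U=\Phi^0(\NN)$ and $U'=\Phi^0((-1)^*\NN^D)=\Phi^1(\NN)^\vee$ are non-zero. By Lemma \ref{basic} their degrees are negative and have sum $\ge-2$. So both degrees are $-1$.

Suppose that $U$ has rank $r\ge2$. For general $p_1,\dots,p_r\in C$, the determinant of the evaluation $U\to\bigoplus P_{p_i}$ is a non-zero multiple of the translate of the theta function $\vartheta$ by $\sum p_i$ plus a constant. Fix $p_3,\dots,p_r$, and take four general points $p,q,p',q'\in C$. The three-term Pl\"ucker relation is a non-trivial linear relation among
$$\vartheta(z-p-q)\vartheta(z-p'-q'),\quad\vartheta(z-p-p')\vartheta(z-q-q'),\quad\vartheta(z-p-q')\vartheta(z-q-p').$$
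Thus, if $2\xi=p+q-p'-q'$, the Kummer images of $\xi$, $\xi+p'-q$ and $\xi+q'-q$ are collinear. By the Gunning-Welters criterion \cite{w1}, a curve of points $2\xi$ with this property is an Abel-Jacobi curve. Letting $p$ vary, we find that $C$ has class $1$, a contradiction.

So $U$ has rank one, and for the same reason so does $U'$. Hence $\chi(\NN)=0$. Moreover $U$ is a line bundle of degree $-1$, so $U\cong\Phi(\OO_A(\Theta)\otimes\alpha)$ for some $\alpha$. The map $U\to\Phi(\NN)$ gives an injection $\OO_C(\Theta)\otimes\alpha\to\NN$. Therefore $2g+1-p_a(C)=\chi(\OO_C(\Theta))\le0$, and we conclude by Proposition \ref{two}.
\end{proof}

\subsection{Proof of the characterization}

\begin{proof} (of Theorem \ref{B}).
For $g\ge6000$ we have $2g\le(g/(6\log g))^2$. So Theorem \ref{main} applies to any Cayley-Bacharach set with $n(\Gamma)\le2g$. It gives $m\le2$, because $3g-324>2g$.

(1) On a Jacobian any $g+2$ points of an Abel-Jacobi curve are dependent. So we may assume that $A$ is not a Jacobian. By Matsusaka's criterion, every effective $1$-cycle of class $\le2$ is then an integral curve of class $2$.

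Let $\Gamma$ be a minimal dependent set with $|\Gamma|\le2g+1$. Let $\MM$ be given by Theorem \ref{main}, and let $\MM'=\ker(\mathrm{ev})$. The sheaves $\MM(-\Theta)$ and $(\MM')^D$ have rank one on an integral curve $C$ of class $2$. Their general twists have sections: for the second sheaf this holds because $\mathrm{ev}$ is not surjective on $H^0(\MM\otimes\alpha)$. By Lemma \ref{special} both have $\chi\ge0$. Since
$$|\Gamma|=\chi(\MM)-\chi(\MM')=2g+\chi(\MM(-\Theta))+\chi((\MM')^D),$$
one of them has $\chi=0$. Lemma \ref{special} gives $p_a(C)=2g+1$, so $A$ is a Prym variety by Proposition \ref{two}.

Conversely, let $A$ be a Prym variety. Take a flat limit of Abel-Prym curves and discard its zero-dimensional associated points. This is an integral curve $C\subset A$ of class $2$ with $p_a(C)\ge2g+1$. By Proposition \ref{two} equality holds, so $\chi(\OO_C(2\Theta))=2g$. By Lemma \ref{special}, $h^0(\OO_C(2\Theta)\otimes\alpha)=2g$ for general $\alpha$. Hence any $2g+1$ points of $C$ are dependent.

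(2) Suppose $m(\Gamma)=2$ and $n=n(\Gamma)\le2g$. Then $m=2$. By Theorem \ref{main}, $\Gamma$ lies on a Cohen-Macaulay curve $C$ of class $2$, and
$$2g-144\le n=4g+1-p_a(C).$$
It suffices to show that $p_a(C)\le2g+1$. Then $n=2g$ and $p_a(C)=2g+1$, and $A$ is a Prym variety by (1).

If $C$ is integral, this is Proposition \ref{two}. If $C$ were not reduced, $\Gamma$ would lie on an Abel-Jacobi curve, and we would have $n\le g+1<2g-144$. In the remaining case $C=C_1\cup C_2$ is a union of two Abel-Jacobi curves, and $C_2=t\pm C_1$ for some $t\in A$ by Torelli's theorem. For the minus sign, $C_1\cap C_2$ is a finite fiber of the sum map $C_1\times C_1\to A$, so it has length $\le2$. For the plus sign we may assume that $C_1$ is not hyperelliptic, as otherwise $-C_1$ is a translate of $C_1$. The difference map is then injective and unramified off the diagonal, so the length is $\le1$. In both cases $p_a(C)=2g-1+\operatorname{length}(C_1\cap C_2)\le2g+1$.
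\end{proof}

\end{document}
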